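\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{openproblem*}{Open problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\title[Long geodesics in Euclidean first-passage percolation]{Long geodesics in Euclidean first-passage percolation: Bigeodesics and the graph infinity Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study shortest paths in a supercritical random geometric graph with a fixed connection radius, built on a Poisson point process in $\R^d$. Let $\chi$ be the upper growth exponent of the standard deviation of the graph distance. We prove two results in every dimension, with no unproven hypothesis. First, the distance between points $s$ apart lies within $s^{\chi+\eps}$ of its linear approximation, outside an event of superpolynomially small probability. Second, the density of vertices through which a geodesic runs for a distance $s$ in both directions is at most $s^{-(d-1)\chi+o(1)}$ along a sequence of scales. Hence there are no bi-infinite geodesics unless the fluctuations are subpolynomial. In the plane we show $\chi\geq 1/5$, which rules out bigeodesics for every supercritical radius. For $d\geq3$ their absence remains conditional on $\chi>0$. As an application we obtain a strong maximum principle for the slope of solutions to the graph infinity Laplace equation.
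\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the bigeodesic problem for the Euclidean graph distance on a random geometric graph in $\R^d$. We bound the density $N(s)$ of vertices which lie at distance at least $s$ from both ends of some geodesic in terms of the fluctuation exponent $\chi$:
\[
\liminf_{s\to\infty}\frac{\log N(s)}{\log s}\leq -(d-1)\chi .
\]
Our starting point is the work of Bungert, Calder and Roith \cite{BCR}. They proved concentration and ratio convergence for this distance on the scale $\sqrt s$, with a connection radius that grows logarithmically, and deduced convergence rates for the graph infinity Laplacian. We keep the radius fixed, at any value above the percolation threshold, and replace $\sqrt s$ by the true order of the fluctuations. This is what gives access to the geodesics.

\medskip
\textbf{First-passage percolation:}
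A bigeodesic is a doubly infinite path all of whose finite segments are shortest paths. The question whether bigeodesics exist goes back to Furstenberg, see \cite{Kesten86,ADH}, and the expected answer is no.

In the plane, bigeodesics with prescribed directions were excluded in \cite{LN,DH}, and in \cite{HN} for Euclidean models. Their complete absence was proved for exponential last-passage percolation in \cite{BHS,BBS}, using exact solvability. A recent preprint \cite{OAI} proves it for nonatomic weights on $\mathbb Z^2$, under a moment condition. Quantitative coalescence on $\mathbb Z^2$ is the subject of \cite{DEP}. These arguments use the ordering of paths in the plane. A random geometric graph has no such ordering even for $d=2$, since its edges can cross.

In general dimension the closest work is that of Alexander \cite{Alex}. He excludes bigeodesics on $\mathbb Z^d$ under three unproven hypotheses: the limit shape is uniformly curved, passage times have exponential tails on the scale of their standard deviation, and the standard deviation grows regularly, like a power. For our model isotropy supplies the curvature. We prove a substitute for the tail bound, and we need no regularity. The only hypothesis left is that the variance exceeds some power of $s$ along some sequence. We prove it for $d=2$. \emph{We do not prove it for $d\geq3$}, where our result on bigeodesics is therefore conditional.

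For isotropic planar models, Basu, Sidoravicius and Sly \cite{BSS} proved concentration on the exact scale of the standard deviation, see also \cite{BSS2}. Our tail bound is weaker by a factor $s^\eps$, but it holds in every dimension.

Several ideas below are borrowed. The straightness estimates follow Newman \cite{Newman} and \cite{HN}. The martingale argument is Kesten's \cite{Kesten93}, and the passage from concentration to the mean follows \cite{Alex93,HN,BCR}. Improving a concentration bound by splitting into shorter segments appears in \cite{Chatterjee,BSS}. Limiting the number of disjoint geodesics by thin cylinders and the BK inequality is the strategy of \cite{BHS}, and a related count underlies \cite{Alex}. The planar lower bound is a change of measure in the spirit of \cite{WA,NP,Howard}.

The step which replaces planar ordering is in Section~\ref{sec:density}. We apply the BK inequality to paths with gaps. This bounds the number of geodesics which are only \emph{nearly} disjoint. Any further geodesic must then run along one of them for a long stretch, and so it passes through one of few marked vertices.

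\medskip
\textbf{Graph PDEs and semi-supervised learning:}
Lipschitz learning extends labels on a graph by solving the graph infinity Laplace equation, see \cite{KRSS,BCR}. The steepest edges of a solution line up along geodesics \cite{LLPSU,KRSS}. In the continuum an affine function attains its maximal slope everywhere. We show that, if $\chi>0$, no solution on the random graph behaves like this: a non-constant entire solution never attains its maximal slope, and in a large domain only a vanishing fraction of the vertices can do so.

\medskip
\textbf{Structure of this paper:}
Section~\ref{sec:setup} contains the model and the main results. Section~\ref{sec:bounds} gives a priori bounds, and Section~\ref{sec:geometry} turns them into geometric information. In Section~\ref{sec:exponent} we identify the exponent which governs the tails, and in Section~\ref{sec:density} we count long geodesics. Section~\ref{sec:application} treats Lipschitz learning. A moment inequality is proved in the appendix.

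\section{Setup and main results}\label{sec:setup}

Throughout, $d\geq2$ and $X$ is a Poisson point process of unit intensity on $\R^d$. We join two points of $X$ by an edge if their distance is at most $h$. The radius $h$ is fixed and larger than the critical radius of continuum percolation. The graph then almost surely has a unique infinite component $\C$, see \cite{MR}.

\subsection{Paths and distances}

A path $p=(p_1,\dots,p_m)$ in the graph has length $L(p):=\sum_i|p_{i+1}-p_i|$. It is a \emph{geodesic} if no path with the same endpoints is shorter. A \emph{bigeodesic} is a doubly infinite self-avoiding path whose finite segments are all geodesics.

For $x\in\R^d$ let $\hat x$ be the closest point of $\C$, with ties broken lexicographically. Let $T(x,y)$ be the length of a geodesic from $\hat x$ to $\hat y$. This is a pseudometric on $\R^d$, and the law of $T(x,y)$ depends only on $|x-y|$. We write $T_s:=T(0,se_1)$. By subadditivity and Lemma~\ref{lem:bounds} below,
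\[
\mu:=\lim_{s\to\infty}\frac{\E T_s}{s}=\inf_{s>0}\frac{\E T_s}{s}\in[1,\infty).
\]

\subsection{Fluctuations and long geodesics}

We define the \emph{excess}
\[
Z(x,y):=T(x,y)-\mu|x-y|,\qquad Z_s:=Z(0,se_1),
\]
and note that $\E Z_s\geq0$. The fluctuation exponent is
\[
\chi:=\max\Big\{0,\ \limsup_{s\to\infty}\frac{\log\Var T_s}{2\log s}\Big\}.
\]
Finally, $N(s)$ is the expected number of points $v\in X\cap[0,1)^d$ which lie on a geodesic with both endpoints at distance at least $s$ from $v$. The function $N$ is non-increasing and bounded by $1$.

\subsection{Constants and symbols}

The constants $C,c>0$ may change from line to line. They depend on $d$, $h$ and on exponents which have been fixed, but never on the large parameter $s$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(s^{-M})$ for every $M$.

We write
\[
a\preceq b
\]
if, for every $\eta>0$, w.o.p.\ the inequality $a\leq s^\eta b$ holds simultaneously for all points and paths that appear in it. Here points and paths are restricted to a ball $B(0,s^{M})$, where $M$ is arbitrary but fixed. We use the following consequence of the Cauchy--Schwarz inequality without comment: an event of superpolynomially small probability contributes $o(1)$ to the expectation of a variable whose $L^2$ norm grows polynomially.

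\subsection{Main results}

The first theorem says that the variance exponent also controls the tails and the mean.

\begin{theorem}[Fluctuations]\label{thm:fluct}
For every $d\geq2$ and every supercritical $h$ the following holds.
\begin{enumerate}
\item \textbf{(Bounds)} We have $\chi\leq\frac12$. If $d=2$, then $\chi\geq\frac15$.
\item \textbf{(Concentration)} For all $\eps,M>0$,
\[
\P\big(|T_s-\mu s|>s^{\chi+\eps}\big)=O(s^{-M}).
\]
\item \textbf{(Ratio convergence)} For all $\eps>0$ we have $\E T_s=\mu s+O(s^{\chi+\eps})$, and hence
\[
\Big|\frac{\E T_s}{\E T_{2s}}-\frac12\Big|=O(s^{\chi-1+\eps}).
\]
\end{enumerate}
\end{theorem}

The second theorem is our main result.

\begin{theorem}[Density of long geodesics]\label{thm:density}
For every $d\geq2$ and every supercritical $h$,
\[
\liminf_{s\to\infty}\frac{\log N(s)}{\log s}\leq-(d-1)\chi .
\]
\end{theorem}

\begin{corollary}[No bigeodesics]\label{cor:bigeodesics}
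Almost surely there is no bigeodesic in each of the following cases.
\begin{enumerate}
\item $d=2$.
\item $d\geq3$, and there are $c>0$ and arbitrarily large $s$ with $\Var T_s\geq s^c$ or $\E T_s-\mu s\geq s^c$.
\end{enumerate}
\end{corollary}

\begin{proof}
In both cases $\chi>0$, by the definition of $\chi$ or by Theorem~\ref{thm:fluct}. Since $N$ is monotone, Theorem~\ref{thm:density} gives $N(s)\to0$. Both halves of a bigeodesic are unbounded, so its vertices are counted by $N(s)$ for every $s$. Hence the expected number of such vertices in any unit cube is zero.
\end{proof}

For $u:\C\to\R$ and $x\in\C$, the slope and the graph infinity Laplacian are
\[
S_u(x):=\max_{y\sim x}\frac{u(y)-u(x)}{|y-x|},\qquad
\mathcal L_\infty u(x):=S_u(x)+\min_{y\sim x}\frac{u(y)-u(x)}{|y-x|},
\]
where $y\neq x$ ranges over the neighbors of $x$. Given $D\subset\C$, we call $x\in D$ \emph{extremal for $D$} if there is some function $u$ with
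\[
\mathcal L_\infty u=0\text{ on }D,\qquad S_u(x)=\sup_D S_u>0 .
\]

\begin{theorem}[Maximum principle for the slope]\label{thm:slope}
Assume $\chi>0$, which is the case if $d=2$.
\begin{enumerate}
\item Almost surely no vertex is extremal for $\C$.
\item If $\Omega\subset\R^d$ is open and bounded, the expected number of vertices which are extremal for $\C\cap s\Omega$ is $o(s^d)$ as $s\to\infty$.
\end{enumerate}
\end{theorem}

\subsection{Outlook}

Corollary~\ref{cor:bigeodesics} reduces the bigeodesic problem for this model to a statement about a single random variable.

\begin{openproblem*}
Show that $\chi>0$ for $d\geq3$.
\end{openproblem*}

Our planar argument gives $\chi\geq(3-d)/(d+3)$, which says nothing for $d\geq3$. We expect that the exponent in Theorem~\ref{thm:density} is optimal and that the lower limit is a limit. We prove neither statement.

\section{Bounds and concentration}\label{sec:bounds}

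\subsection{Results from percolation theory}

We use two published results.

The first is due to Penrose \cite[Proposition 3]{Penrose}, and we quote it in the form given in \cite[Section 2.1]{AV}. Let $r=3^jh$ with $j$ large. With probability at least $1-e^{-cr}$, the graph restricted to a given cube of side $r$ has exactly one component of diameter larger than $r/100$, and this component comes within $r/100$ of every point of the cube.

We call the cube \emph{good} if this holds and, in addition, the large component is part of $\C$. The large components of concentric cubes of sides $r,3r,9r,\dots$ are nested whenever they exist. Hence a cube is good with probability at least $1-Ce^{-cr}$.

The second is the BK inequality for Poisson processes \cite{vdB}, \cite[Chapter 2]{MR}. Let $E$ be an increasing event which depends on $X$ in a bounded set. A \emph{witness} for $E$ is a subset of $X$ which, as a configuration by itself, belongs to $E$. Then
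\begin{equation}\label{eq:BK}
\P(\text{there are $k$ pairwise disjoint witnesses for }E)\leq\P(E)^k .
\end{equation}

\subsection{Bounds}

\begin{lemma}\label{lem:unique}
Almost surely, any two vertices of the same component are joined by exactly one geodesic. The intersection of two geodesics is empty or a subpath of both. A geodesic of length $L$ has at most $2L/h+2$ vertices.
\end{lemma}

\begin{proof}
Paths of bounded length from a given vertex stay in a bounded set, so geodesics exist. The functions $|x_i-x_j|$, $i<j$, are linearly independent and analytic on the connected set where the points are distinct. Thus two different finite sets of edges almost surely have different total lengths. This gives uniqueness, and with it the statement on intersections. Two consecutive edges of a geodesic have total length larger than $h$, since otherwise their common vertex could be skipped.
\end{proof}

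\begin{lemma}\label{lem:bounds}
For all $q\geq1$ we have $\|T_s\|_{L^q}\leq C_q(1+s)$. Moreover,
\[
|x-\hat x|\preceq1,\qquad T(x,y)\preceq1+|x-y|,
\]
the finite components have diameter $\preceq1$, and every path $p=(p_1,\dots,p_m)$ satisfies
\begin{equation}\label{eq:anypath}
T(p_1,p_m)-L(p)\preceq1 .
\end{equation}
\end{lemma}

\begin{proof}
Let $x,y$ be within $r/10$ of the center of a good cube of side $r$. Then $|x-\hat x|\leq r/100$. Since $\hat x$ is connected to infinity, it lies in the large component of the cube, and so does $\hat y$. A path between them inside the cube, with as few vertices as possible, meets every set of diameter $h$ at most twice. Hence $T(x,y)\leq Cr^d$. For the same reason, a component which comes within $r/10$ of the center and has diameter at least $r$ must be $\C$.

It follows that $\sup_{|x|\leq1}T(0,x)$ has all moments, and the triangle inequality gives the $L^q$ bound. If $r$ is comparable to a small power of $s$, then w.o.p.\ all cubes of side $r$ centered at points of $\mathbb Z^d\cap B(0,2s^M)$ are good. This gives the next three claims. Finally, \eqref{eq:anypath} is trivial if $p\subset\C$, and otherwise $|p_1-p_m|\preceq1$.
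\end{proof}

\begin{lemma}[Locality]\label{lem:local}
Let $X'$ be a copy of $X$, coupled to it in any way, and let $\eta>0$. W.o.p.\ the following holds for $x,y\in B(0,s^M)$. If $X=X'$ on $B(x,s^\eta)$, then $\hat x$ is the same for both processes. If $X=X'$ on $B(x,s^\eta(1+|x-y|))$, then $T(x,y)$ is the same for both.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:bounds} to both processes. A vertex within $s^{\eta/2}$ of $x$ belongs to the infinite component if and only if its component has diameter larger than $s^{\eta/2}$. This can be decided inside $B(x,s^\eta)$, which proves the first claim. In the second case the same argument applies to $\hat y$. Both geodesics have length at most $s^{\eta/2}(1+|x-y|)$, so each of them is a path in the other process.
\end{proof}

\subsection{Concentration on the diffusive scale}

We define the tail exponent
\[
\chi_*:=\inf\{a\geq0:\ |Z_s|\leq s^a\text{ w.o.p.}\}.
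\]
Since $\Var T_s\leq\E Z_s^2$, we have $\chi\leq\chi_*$.

\begin{proposition}\label{prop:half}
It holds that $\chi_*\leq\frac12$.
\end{proposition}

\begin{proof}
\textbf{Step 1: Fluctuations.}
We regard $T_s$ as a function of finitely many independent variables: the restrictions of $X$ to the unit lattice cubes which meet $B(0,s^2)$, and the restriction to the rest of space. Let $T_s^{(i)}$ be the value after resampling the $i$-th variable, and let $D_i:=(T_s^{(i)}-T_s)_+$. By Lemma~\ref{lem:local}, w.o.p.\ the last variable has $D_i=0$.

Let $\gamma$ be the geodesic for $T_s$. Its parts before the first and after the last visit to the $i$-th cube are paths in the resampled process. Lemma~\ref{lem:bounds}, applied to that process, gives $D_i\preceq1$. If the cube contains no vertex of $\gamma$ and is at distance more than $s^\eta$ from $0$ and $se_1$, then w.o.p.\ $D_i=0$, by Lemma~\ref{lem:local}. By Lemma~\ref{lem:unique}, $\gamma$ has $\preceq s$ vertices. Hence $\sum_iD_i^2\preceq s$. Lemma~\ref{lem:moments} in the appendix and Markov's inequality yield
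\begin{equation}\label{eq:sqrt}
|T_s-\E T_s|\preceq s^{1/2}.
\end{equation}

\textbf{Step 2: The mean.}
On the geodesic for $T_{2s}$, let $z$ be the first vertex with $|z|\geq s-2h$, and let $z'$ be the last vertex with $|z'-2se_1|\geq s-2h$. W.o.p.\ we have $|z|,|z'-2se_1|\leq s-h$, and $z'$ does not come before $z$. Therefore
\begin{equation}\label{eq:split}
T_{2s}\geq T(0,z)+T(z',2se_1).
\end{equation}
Apply \eqref{eq:sqrt} to the points of a $1$-net of each of the two spheres of radius $s$ around $0$ and $2se_1$. With Lemma~\ref{lem:bounds} we get $2\E T_s-T_{2s}\preceq s^{1/2}$. Thus, for each $\eta>0$ and all large $s$,
\[
\E Z_{2s}\geq2\E Z_s-s^{1/2+\eta}.
\]
We iterate this along $s,2s,4s,\dots$ and use $\E Z_t/t\to0$. For $\eta<\frac12$ this gives
\[
0\leq\E Z_s\leq\sum_{j\geq0}2^{-j-1}(2^js)^{1/2+\eta}\leq Cs^{1/2+\eta}.
\]
Together with \eqref{eq:sqrt}, this proves the claim.
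\end{proof}

The definition of $\chi_*$ implies the uniform bound
\begin{equation}\label{eq:uniform}
|Z(x,y)|\preceq(1+|x-y|)^{\chi_*}.
\end{equation}
Indeed, by Lemma~\ref{lem:bounds} it suffices to consider lattice points with $|x-y|\geq s^\eta$, and for these we can take a union bound.

\section{Geometry of geodesics}\label{sec:geometry}

In this section we put
\[
\xi:=\frac{1+\chi_*}{2}\in\Big[\frac12,\frac34\Big].
\]

\subsection{Straightness}

\begin{lemma}\label{lem:straight}
Let $x\neq y$ be vertices of $\C$ and let $z$ lie on the geodesic between them. Then
\begin{enumerate}
\item $\dist(z,[x,y])\preceq(1+|x-y|)^\xi$,
\item the distance from $z$ to the ray from $x$ through $y$ is $\preceq(1+|z-x|)^\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\delta:=|x-z|+|z-y|-|x-y|$. Since $z$ lies on the geodesic,
\[
\mu\delta=Z(x,y)-Z(x,z)-Z(z,y).
\]
Both $|x-z|$ and $|z-y|$ are at most $T(x,y)\preceq1+|x-y|$. So \eqref{eq:uniform} gives $\delta\preceq(1+|x-y|)^{\chi_*}$. The first claim follows from the elementary bound $\dist(z,[x,y])\leq C(\delta|x-y|)^{1/2}+C\delta$.

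For the second claim we may assume $|z-x|\geq1+h$. Put $z_0:=z$. Let $z_{i+1}$ be the first vertex after $z_i$ with $|z_{i+1}-x|\geq2|z_i-x|$. If there is none, put $z_{i+1}:=y$ and stop. In either case $|z_{i+1}-x|\leq3|z_i-x|$. By the first claim, applied to the geodesic from $x$ to $z_{i+1}$, the directions of $z_i-x$ and $z_{i+1}-x$ differ by $\preceq|z_i-x|^{\xi-1}$. Summing the geometric series, we find that the directions of $z-x$ and $y-x$ differ by $\preceq|z-x|^{\xi-1}$.
\end{proof}

\subsection{Moving the endpoints}

For a unit vector $e$ write $z^\perp:=z-(z\cdot e)e$, and let
\[
Q_e(\rho):=\{z\in\R^d:\ |z\cdot e|\leq\rho,\ |z^\perp|\leq\rho^\xi\}.
\]
We call two translates $A,B$ of $Q_e(\rho)$ \emph{aligned} if, for all $x\in A$ and $y\in B$,
\[
(y-x)\cdot e\geq20\rho\qquad\text{and}\qquad|(y-x)^\perp|\leq\rho^{\xi-1}\,(y-x)\cdot e .
\]
The next lemma shows that the excess between aligned cylinders varies only on the scale that belongs to $\rho$, however far apart they are.

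\begin{lemma}\label{lem:move}
Let $s^{1/2}\leq\rho\leq s$ and let $A,B$ be aligned. Then
\[
|Z(x,y)-Z(x',y')|\preceq\rho^{\chi_*}\qquad\text{for }x,x'\in A,\ y,y'\in B.
\]
\end{lemma}

\begin{proof}
By symmetry it suffices to bound $Z(x',y)-Z(x,y)$ from above. Let $z$ be the first vertex on the geodesic from $\hat x$ to $\hat y$ with $|z-x|\geq10\rho$. The direction of $\hat y-\hat x$ differs from $e$ by $\preceq\rho^{\xi-1}$. Hence Lemma~\ref{lem:straight}(2) gives $|(z-x)^\perp|\preceq\rho^\xi$ and, w.o.p., $(z-x)\cdot e\geq9\rho$.

Let $q$ be either $z$ or $y$. For all $a\in[x,x']$, the direction of $q-a$ is within an angle $\theta\preceq\rho^{\xi-1}$ of $e$. Integrating the gradient of $|q-\cdot\,|$ along $[x,x']$, we obtain
\begin{equation}\label{eq:taylor}
\big||q-x'|-|q-x|+(x'-x)\cdot e\big|\leq C(\rho\theta^2+\rho^\xi\theta)\preceq\rho^{\chi_*}.
\end{equation}
Since $z$ lies on the geodesic, $T(x',y)-T(x,y)\leq T(x',z)-T(x,z)$. This means
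\begin{align*}
Z(x',y)-Z(x,y)\leq{}&Z(x',z)-Z(x,z)\\
&+\mu\big(|z-x'|-|z-x|\big)-\mu\big(|y-x'|-|y-x|\big).
\end{align*}
The first line is $\preceq\rho^{\chi_*}$ by \eqref{eq:uniform}. So is the second, by \eqref{eq:taylor}.
\end{proof}

\subsection{Coarse graining}\label{sec:coarse}

Assume $\chi_*>0$. We fix a small exponent $b>0$, with $b\leq\chi_*/20$, and set
\[
b':=\frac{10b}{\chi_*}\in\Big[20b,\frac12\Big],\qquad r:=s^{1-b},\qquad\rho:=s^{1-b'}.
\]
In particular $\rho^{\chi_*}=s^{\chi_*-10b}$. Given a unit vector $e$, consider the tube
\[
\mathsf T_e:=\{z:\ |z\cdot e|\leq4s,\ |z^\perp|\leq s^{\xi+b}\}.
\]
We choose translates of $Q_e(\rho)$ which meet the tube, called \emph{cells}, such that every ball of radius $2h$ centered in the tube lies in a cell. This can be done with at most
\[
C\,\frac s\rho\Big(\frac{s^{\xi+b}}{\rho^\xi}\Big)^{d-1}\leq Cs^{db'}
\]
cells. Let $\mathcal P$ be the set of pairs of cells $(A,B)$ for which there are $x\in A$ and $y\in B$ with $|y-x|=r$ and $(y-x)\cdot e\geq0$. For each pair we fix one such choice and put $Z_{AB}:=Z(x,y)$. Then
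\begin{equation}\label{eq:pairs}
\#\mathcal P\leq Cs^{2db'},\qquad\text{and }Z_{AB}\text{ has the law of }Z_r .
\end{equation}
Any two points of the tube whose distance is within $2h$ of $r$ belong, in one of the two orders, to $A\times B$ for some $(A,B)\in\mathcal P$.

For large $s$ all pairs in $\mathcal P$ are aligned. Indeed, the transversal separation is at most $Cs^{\xi+b}$, the longitudinal one is at least $r/2$, and
\[
\frac{s^{\xi+b}}r=s^{\xi-1+2b},\qquad\text{while}\qquad\rho^{\xi-1}\geq s^{\xi-1+5b}.
\]
Lemma~\ref{lem:move} therefore gives
\begin{equation}\label{eq:cell}
|Z(x,y)-Z_{AB}|\preceq s^{\chi_*-10b}\qquad\text{for }(A,B)\in\mathcal P,\ x\in A,\ y\in B .
\end{equation}

We will cut geodesics into \emph{blocks} as follows. Starting from one end, a block runs until the first vertex at distance at least $r$ from its initial vertex. The next block starts there. The endpoints of a block are at a distance between $r$ and $r+h$. At the end there is a remainder whose endpoints are at distance less than $r$.

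\section{The fluctuation exponent}\label{sec:exponent}

\subsection{Large fluctuations are typical}

The exponent $\chi_*$ could a priori be determined by very rare events. We show that it is not.

\begin{proposition}\label{prop:L1}
If $\chi_*>0$, then $\limsup_{t\to\infty}\log\E|Z_t|/\log t=\chi_*$.
\end{proposition}

\begin{proof}
The upper limit is at most $\chi_*$. Suppose that $\E|Z_t|\leq t^{\chi_*-\kappa}$ for some $\kappa\in(0,\chi_*)$ and all large $t$. We use the coarse graining with $e=e_1$, and with $b$ so small that $2db'\leq\kappa/8$. Put $\lambda:=s^{\chi_*-2b}$. Markov's inequality gives
\begin{equation}\label{eq:markov}
\P(|Z_r|\geq\lambda/2)\leq2s^{2b-\kappa}\leq2s^{-3\kappa/4}.
\end{equation}
We will prove
\begin{equation}\label{eq:improved}
|Z_s|\preceq s^b\lambda+r^{\chi_*}\leq2s^{\chi_*-b\chi_*},
\end{equation}
which contradicts the definition of $\chi_*$.

\textbf{Step 1: Upper tail.}
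Let $n:=\lfloor s/r\rfloor\leq s^b$ and $Y_i:=Z(ire_1,(i+1)re_1)$. Then
\[
Z_s\leq\sum_{0\leq i<n}Y_i+Z(nre_1,se_1),
\]
and by \eqref{eq:uniform} every term is $\preceq r^{\chi_*}$. It suffices to show that the number of $i$ with $Y_i>\lambda$ is $\preceq1$.

Fix $\eta>0$. Let $Y_i'$ be the value of $Y_i$ after resampling $X$ outside $B(ire_1,2s^\eta r)$, independently for each $i$. By Lemma~\ref{lem:local}, w.o.p.\ $Y_i'=Y_i$ for all $i$. The indices split into at most $Cs^\eta$ classes, on each of which the $Y_i'$ are independent. By \eqref{eq:markov}, the probability that at least $\log s$ variables in a given class exceed $\lambda$ is at most $(2s^{b-3\kappa/4})^{\log s}$. This is superpolynomially small.

\textbf{Step 2: Lower tail.}
Let $E$ be the event that, for some $(A,B)\in\mathcal P$, there is a path $p$ in $B(0,s^2)$ with endpoints $x\in A$ and $y\in B$ such that
\[
L(p)\leq\mu|x-y|-\lambda .
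\]
This event is increasing. By \eqref{eq:anypath} and \eqref{eq:cell}, w.o.p.\ it implies $Z_{AB}\leq-\lambda/2$ for some pair. Hence \eqref{eq:pairs} and \eqref{eq:markov} give $\P(E)\leq s^{-\kappa/2}$ for large $s$. By \eqref{eq:BK}, w.o.p.\ $E$ has fewer than $\log s$ disjoint witnesses.

By Lemma~\ref{lem:straight}, the geodesic for $T_s$ lies in $\mathsf T_{e_1}$ w.o.p. We cut it into blocks with endpoints $z_0,\dots,z_m$ and a remainder from $z_m$ to $z_{m+1}$. Each block has length at least $r$, so $m\preceq s^b$. By the triangle inequality in $\R^d$,
\[
Z_s\geq\sum_{i=0}^{m}Z(z_i,z_{i+1})-\mu|z_0|-\mu|z_{m+1}-se_1| .
\]
A block with excess at most $-\lambda$ is a witness for $E$, and blocks which are not consecutive are disjoint. So w.o.p.\ there are at most $2\log s$ such blocks. For these and for the remainder we use \eqref{eq:uniform}. All other blocks have excess larger than $-\lambda$. This proves \eqref{eq:improved}.
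\end{proof}

\begin{proposition}\label{prop:equal}
It holds that $\chi=\chi_*$.
\end{proposition}

\begin{proof}
Otherwise $\chi_*>0$, and $\Var T_t\leq t^{2(\chi_*-\kappa)}$ for some $\kappa\in(0,\chi_*)$ and all large $t$. We use the coarse graining with $e=e_1$, and with $b$ so small that $db'+9b\leq\kappa$.

Split the geodesic for $T_{2r}$ as in \eqref{eq:split}, with $r$ in place of $s$. W.o.p.\ it lies in the tube, and \eqref{eq:cell} applies to both $(0,z)$ and $(z',2re_1)$. Thus, w.o.p.,
\[
Z_{2r}\geq2\min_{\mathcal P}Z_{AB}-s^{\chi_*-9b}.
\]
By \eqref{eq:pairs},
\[
\E\min_{\mathcal P}Z_{AB}\geq\E Z_r-(\#\mathcal P\cdot\Var T_r)^{1/2}\geq\E Z_r-Cs^{\chi_*-9b}.
\]
Hence $\E Z_{2r}\geq2\E Z_r-r^{\chi_*-8b}$ for all large $r$. Iterating as in the proof of Proposition~\ref{prop:half}, we get $\E Z_r\leq Cr^{\chi_*-8b}$. But then
\[
\E|Z_r|\leq\E Z_r+(\Var T_r)^{1/2}\leq Cr^{\chi_*-8b},
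\]
contrary to Proposition~\ref{prop:L1}.
\end{proof}

From now on we write $\chi$ for $\chi_*$. The following consequence is the only lower bound that enters the proof of Theorem~\ref{thm:density}.

\begin{corollary}\label{cor:slow}
If $0<\eps<\chi$, there are arbitrarily large $r$ with
\[
\P(Z_r\geq r^{\chi-\eps})\geq r^{-\eps}.
\]
\end{corollary}

\begin{proof}
Since $\E Z_r\geq0$, we have $\E|Z_r|\leq2\E(Z_r)_+$. By Proposition~\ref{prop:L1}, $\E(Z_r)_+\geq r^{\chi-\eps/3}$ for arbitrarily large $r$. On the other hand,
\[
\E(Z_r)_+\leq r^{\chi-\eps}+r^{\chi+\eps/3}\,\P(Z_r\geq r^{\chi-\eps})+o(1).\qedhere
\]
\end{proof}

\subsection{A lower bound in the plane}

\begin{proposition}\label{prop:plane}
If $d=2$, then $\chi\geq\frac15$.
\end{proposition}

\begin{proof}
\textbf{Step 1: Paths wiggle.}
Choose $K>0$ so large that $\int_{|z|\leq h}e^{-Kz_2^2}\,dz\leq e^{-2}$. Consider self-avoiding paths which start in $B(0,s)$ and have $n$ edge vectors $z^{1},\dots,z^{n}$. By the Mecke formula, the expected number of such paths with $\sum_i(z^i_2)^2\leq n/K$ is at most $\pi s^2e^{-n}$. The geodesic $\gamma$ for $T_s$ has at least $s/(2h)$ edges w.o.p. So w.o.p.\ it satisfies
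\[
\sum_i(z^i_2)^2\geq cs .
\]

\textbf{Step 2: Compression.}
Fix a small $\eps>0$ and put
\[
R:=[-s,2s]\times[-s^{\xi+\eps},s^{\xi+\eps}],\qquad t:=|R|^{-1/2},\qquad\Phi(x_1,x_2):=(x_1,(1-t)x_2).
\]
By Lemma~\ref{lem:straight}, $\gamma\subset R$ w.o.p. For $|z|\leq h$ we have $|\Phi z|\leq|z|-tz_2^2/(2h)$. Hence $\Phi(\gamma)$ is a path in the configuration $\Phi(X\cap R)$, and it is shorter than $\gamma$ by at least $cts$. It follows that w.o.p.\ this configuration has the following property $F$: it contains a path from $B(0,s^\eps)$ to $B(se_1,s^\eps)$ of length at most
\[
\mu s+s^{\chi+\eps}-cts .
\]

\textbf{Step 3: Change of measure.}
The configuration $\Phi(X\cap R)$ is a Poisson process of intensity $(1-t)^{-1}$ on $\Phi(R)$. Its density with respect to the process of unit intensity has second moment
\[
\exp\Big(|\Phi(R)|\frac{t^2}{(1-t)^2}\Big)\leq e^2 .
\]
By the Cauchy--Schwarz inequality, $X\cap\Phi(R)$ has property $F$ with probability at least $c$.

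On the other hand, by \eqref{eq:anypath} and \eqref{eq:uniform}, w.o.p.\ every path of $X\cap\Phi(R)$ between these two balls has length at least $\mu s-Cs^{\chi+\eps}$. Therefore $ts\leq Cs^{\chi+\eps}$ for large $s$. Since $ts=cs^{(1-\xi-\eps)/2}$ and $\eps$ is arbitrary, we get $\chi\geq(1-\xi)/2=(1-\chi)/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fluct}]
The bounds are Propositions~\ref{prop:half} and \ref{prop:plane}. The concentration statement is Proposition~\ref{prop:equal}. It implies the estimate for the mean, and hence for the ratio.
\end{proof}

\section{The density of long geodesics}\label{sec:density}

In this section we prove Theorem~\ref{thm:density}. We may assume $\chi>0$, because $N\leq1$. Fix a small $b>0$ and use the coarse graining of Section~\ref{sec:coarse}, for an arbitrary direction $e$. By isotropy, no estimate depends on $e$.

We let $s\to\infty$ along a sequence for which $r=s^{1-b}$ satisfies Corollary~\ref{cor:slow} with $\eps=b/20$. Since $\chi\leq\frac12$, this gives
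\begin{equation}\label{eq:slow}
\P\big(Z_r\geq s^{\chi-0.55b}\big)\geq s^{-b/20}.
\end{equation}
All statements about overwhelming probability refer to this sequence. We put
\[
\lambda:=s^{\chi-0.9b},\qquad k:=\lceil s^{b/10}\rceil,
\]
and record that
\begin{equation}\label{eq:scales}
k(k\rho)^\chi\leq Cs^{\chi-9.8b},\qquad k\rho=o(r).
\end{equation}

\subsection{Fast geodesics are few}

Let $(A,B)\in\mathcal P$. We call a geodesic in $\C$ with endpoints $x\in A$ and $y\in B$ \emph{fast} if $Z(x,y)\leq\lambda$. We call two geodesics \emph{nearly disjoint} if their intersection is empty or is a subpath of length at most $\rho$.

\begin{proposition}\label{prop:few}
W.o.p.\ there is no pair $(A,B)\in\mathcal P$ which is joined by $k$ pairwise nearly disjoint fast geodesics.
\end{proposition}

\begin{proof}
By \eqref{eq:pairs} it suffices to treat one pair $(A,B)$.

\textbf{Step 1: Paths with gaps.}
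Let $x\in A$ and $y\in B$. An \emph{interrupted path} from $x$ to $y$ is a list of paths $p^1,\dots,p^j$ in $X\cap B(0,s^2)$, with $1\leq j\leq k$. Its \emph{gaps} are the $j+1$ line segments from $x$ to the start of $p^1$, from the end of each $p^i$ to the start of $p^{i+1}$, and from the end of $p^j$ to $y$. We require that each gap has Euclidean length at most $2k\rho$. The \emph{cost} of the interrupted path is
\[
\sum_{i=1}^jL(p^i)+\mu\cdot(\text{total Euclidean length of the gaps}).
\]
Let $E$ be the event that, for some $x\in A$ and $y\in B$, there is an interrupted path from $x$ to $y$ of cost at most $\mu|x-y|+2\lambda$. This event is increasing, and the vertices of such an interrupted path form a witness.

\textbf{Step 2: The probability of $E$.}
Take an interrupted path as in the definition of $E$. We use the triangle inequality for $T$, with \eqref{eq:anypath} for the pieces and \eqref{eq:uniform} for the gaps. This gives
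\[
Z(x,y)-2\lambda\preceq k(k\rho)^\chi .
\]
By \eqref{eq:scales} and \eqref{eq:cell}, w.o.p.\ the event $E$ therefore implies $Z_{AB}\leq3\lambda<s^{\chi-0.55b}$. Now \eqref{eq:slow} yields
\[
\P(E)\leq1-\tfrac12s^{-b/20}
\]
for large $s$. By \eqref{eq:BK}, the probability that $E$ has $k$ disjoint witnesses is at most $\exp(-\frac12s^{b/20})$.

\textbf{Step 3: Producing disjoint witnesses.}
Suppose that $\gamma_1,\dots,\gamma_k$ are pairwise nearly disjoint fast geodesics from $A$ to $B$. W.o.p.\ they lie in $B(0,s^2)$. From each $\gamma_i$ we delete all vertices which it shares with another $\gamma_l$. By Lemma~\ref{lem:unique}, this removes at most $k-1$ subpaths, each of length at most $\rho$. What remains consists of at most $k$ paths. It is not empty, because $k\rho=o(r)$.

Each gap replaces a stretch of $\gamma_i$ of length at most $(k-1)\rho+kh\leq2k\rho$. So we have obtained an interrupted path between the endpoints $x,y$ of $\gamma_i$. If a gap runs from $a$ to $a'$, its cost exceeds the length of the stretch it replaces by
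\[
\mu|a-a'|-T(a,a')=-Z(a,a')\preceq(k\rho)^\chi .
\]
By \eqref{eq:scales}, w.o.p.\ the total cost is at most $L(\gamma_i)+\lambda\leq\mu|x-y|+2\lambda$.

The $k$ interrupted paths have pairwise disjoint vertex sets. They are thus $k$ disjoint witnesses for $E$, which w.o.p.\ do not exist.
\end{proof}

\begin{corollary}[Marked vertices]\label{cor:marks}
There is a random set $\mathcal M\subset\C$ with $\#\mathcal M\preceq s^{(2d+2)b'}$ which meets every fast geodesic, for every pair in $\mathcal P$.
\end{corollary}

\begin{proof}
For each pair choose a maximal family of pairwise nearly disjoint fast geodesics. By Proposition~\ref{prop:few}, w.o.p.\ each family has fewer than $k$ members. On each member we mark the first vertex at or after every multiple of $\rho/2$ of arclength, starting with $0$. For large $s$, every subpath of length larger than $\rho$ then contains a marked vertex. Each member has length $\preceq r$, and so it carries $\preceq s^{b'}$ marks.

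A fast geodesic either belongs to the family of its pair or, by maximality, shares with some member a subpath of length larger than $\rho$. In both cases it contains a marked vertex. By \eqref{eq:pairs}, the total number of marks is $\preceq s^{2db'}k\,s^{b'}$.
\end{proof}

\subsection{Counting}

Let $V_e$ be the set of vertices $v$ which lie on a geodesic whose endpoints $x,y$ satisfy
\[
s\leq|x-v|\leq s+h,\qquad s\leq|y-v|\leq s+h,\qquad\Big|\frac{y-x}{|y-x|}-e\Big|\leq s^{\xi-1}.
\]
This is a stationary point process.

\begin{proposition}\label{prop:count}
It holds that $\#(V_e\cap Q_e(s))\preceq s^{1+(4d+4)b'}$.
\end{proposition}

\begin{proof}
Let $v\in V_e\cap Q_e(s)$ and let $\gamma$ be a geodesic as in the definition of $V_e$. W.o.p.\ $\gamma\subset\C$, by Lemma~\ref{lem:bounds}. By Lemma~\ref{lem:straight}, all vertices of $\gamma$, including $v$, are within distance $\preceq s^\xi$ of $[x,y]$. So w.o.p.\ $\gamma\subset\mathsf T_e$.

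Cut the part of $\gamma$ from $v$ to $y$ into blocks, with endpoints $v=z_0,z_1,\dots,z_m$. Then $m\geq s/(r+h)-1\geq s^b/2$. Lengths add up along a geodesic, so the triangle inequality in $\R^d$ and \eqref{eq:uniform} give
\[
\sum_{i<m}Z(z_i,z_{i+1})\leq Z(v,z_m)\preceq s^\chi .
\]
The smallest term is therefore $\preceq s^{\chi-b}$, and w.o.p.\ it is at most $\lambda$. The corresponding block is a fast geodesic for some pair in $\mathcal P$, so it contains a vertex of $\mathcal M$. The same holds for the part of $\gamma$ from $v$ to $x$.

Hence $v$ lies on the unique geodesic between two vertices of $\mathcal M\cap\mathsf T_e$. There are at most $(\#\mathcal M)^2$ such geodesics. By Lemmas~\ref{lem:unique} and \ref{lem:bounds}, each has $\preceq s$ vertices. The claim follows from Corollary~\ref{cor:marks}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
The cylinder $Q_e(s)$ has volume $cs^{1+(d-1)\xi}$. The number of Poisson points in it has a polynomially bounded second moment. Proposition~\ref{prop:count} thus shows that, for large $s$ in our sequence, the intensity of $V_e$ is at most
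\[
s^{-(d-1)\xi+(4d+5)b'}.
\]

Let $v$ be a vertex counted by $N(s)$. We truncate its geodesic, on each side of $v$, at the first vertex at distance at least $s$ from $v$. This shows that $v\in V_e$ for some $e$ in a fixed $s^{\xi-1}$-net of the unit sphere. The net can be chosen with at most $Cs^{(d-1)(1-\xi)}$ elements. Since $2\xi-1=\chi$, we conclude that
\[
N(s)\leq Cs^{-(d-1)\chi+(4d+5)b'}
\]
for arbitrarily large $s$. Finally, $b'=10b/\chi$ can be made arbitrarily small.
\end{proof}

\begin{remark}
The assumption $\chi>0$ is used twice. It makes the errors from moving endpoints and from filling gaps small compared with the threshold in \eqref{eq:slow}. It also makes the final exponent negative: there are fewer geodesics, counted over all directions, than would be needed to fill space.
\end{remark}

\section{Application to Lipschitz learning}\label{sec:application}

We first recall how the steepest edges of a solution are arranged, see \cite{LLPSU,KRSS}.

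\begin{lemma}\label{lem:steepest}
Let $\mathcal L_\infty u=0$ on $D\subset\C$, and let $x\in D$ satisfy $S_u(x)=\sup_DS_u=:\Lambda>0$. Then there is a self-avoiding path through $x$ which, in each direction, is infinite or ends at a vertex outside $D$, and which has the following property. A finite segment of it is a geodesic whenever the geodesic between the endpoints of the segment lies in $D$.
\end{lemma}

\begin{proof}
At a vertex of $D$, the equation says that the steepest ascent equals the steepest descent. In particular $|u(y)-u(z)|\leq\Lambda|y-z|$ on every edge with an endpoint in $D$.

Let $x_1$ be a neighbor of $x$ with $u(x_1)-u(x)=\Lambda|x_1-x|$. If $x_1\in D$, its steepest descent is $\Lambda$, so it has an ascending edge of slope $\Lambda$ as well. We continue in this way, and we do the same downwards from $x$. Along the resulting path $u$ increases strictly, at rate $\Lambda$. A segment from $y$ to $z$ therefore has length $|u(y)-u(z)|/\Lambda$. No path from $y$ to $z$ inside $D$ is shorter.
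\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slope}]
Since $\chi>0$, Theorem~\ref{thm:density} gives $N(t)\to0$, and there is no bigeodesic. If a vertex were extremal for $\C$, Lemma~\ref{lem:steepest} would produce a bigeodesic. This proves the first claim.

For the second claim fix $t>0$. For $x\in\C$ let $R(x)$ be the smallest radius $R\geq t+h$ such that all geodesics between vertices of $\C$ at distance at most $t+h$ from $x$ lie in the closed ball of radius $R$ around $x$. It is almost surely finite.

Suppose that $x$ is extremal for $\C\cap s\Omega$ and that $\dist(x,\partial(s\Omega))>R(x)$. Follow the path of Lemma~\ref{lem:steepest} in both directions, until the first vertices at distance at least $t$ from $x$. The segment between them is a geodesic, so $x$ is among the vertices counted by $N(t)$. The expected number of such $x$ is at most $N(t)|\Omega|s^d$.

By stationarity and dominated convergence, the expected number of $x\in\C\cap s\Omega$ with $\dist(x,\partial(s\Omega))\leq R(x)$ is $o(s^d)$. We let $s\to\infty$ and then $t\to\infty$.
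\end{proof}

\appendix

\section{A moment inequality}

The following is an $L^q$ form of Kesten's martingale argument \cite{Kesten93}.

\begin{lemma}\label{lem:moments}
Let $q\geq2$ and let $F\in L^q$ be a function of independent random variables $W_1,\dots,W_n$. Let $F^{(i)}$ be obtained by replacing $W_i$ with an independent copy, and let $D_i:=(F^{(i)}-F)_+$. Then
\[
\|F-\E F\|_{L^q}\leq C_q\Big\|\Big(\sum_iD_i^2\Big)^{1/2}\Big\|_{L^q},
\]
where $C_q$ depends only on $q$.
\end{lemma}

\begin{proof}
Let $\mathcal F_i:=\sigma(W_1,\dots,W_i)$. The martingale increments of $F$ are $\Delta_i=\E[F-F^{(i)}\,|\,\mathcal F_i]$. Given $\mathcal F_{i-1}$, the variable $F-F^{(i)}$ is symmetric. Jensen's inequality therefore gives, for $a\in\{2,q\}$,
\[
\E[|\Delta_i|^a\,|\,\mathcal F_{i-1}]\leq2\,\E[D_i^a\,|\,\mathcal F_{i-1}].
\]
We use two inequalities from \cite{Burkholder}. The first is
\[
\E\Big|\sum_i\Delta_i\Big|^q\leq C_q\,\E\Big(\sum_i\E[\Delta_i^2\,|\,\mathcal F_{i-1}]\Big)^{q/2}+C_q\sum_i\E|\Delta_i|^q .
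\]
The second says that, for non-negative random variables $U_i$,
\[
\Big\|\sum_i\E[U_i\,|\,\mathcal F_{i-1}]\Big\|_{L^{q/2}}\leq C_q\Big\|\sum_iU_i\Big\|_{L^{q/2}} .
\]
Taking $U_i=D_i^2$ and using $\sum_iD_i^q\leq(\sum_iD_i^2)^{q/2}$ completes the proof.
\end{proof}

\end{document}
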